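\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,fullpage,mathpazo}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Psplit}{\mathcal P_{\mathrm{split}}}

\title{Beyond the Split Closure:\\ A Subpolynomial Approximation for Periodic Timetabling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
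\maketitle

\begin{abstract}
Dual bounds are the weak point of exact methods for the Periodic Event Scheduling Problem (PESP). Lindner and Masing described the split closure of PESP, observed that it leaves a substantial gap, and called for stronger cuts. We first determine how large this gap can be: On instances with $n$ events and only free activities, the worst-case ratio between the minimum weighted slack and the split bound is $\Theta(n)$, already for period time $T=n^3$. Our main result is that a time-indexed Sherali--Adams relaxation of level $O(\log^2(nT))$ reduces the ratio to $(nT)^{o(1)}$. A timetable within this ratio can be found deterministically in time quasi-polynomial in $nT$. Level $O(\log(nT))$ suffices for the ratio $O((nT)^\varepsilon)$, and level $(nT)^{\varepsilon}$ gives a polylogarithmic ratio. The proof rests on a rounding theorem for arbitrary systems of monotone two-variable constraints over large domains. The same theorem gives quasi-polynomial-time $n^{o(1)}$-approximations for minimum length-bounded cuts, where the best known polynomial-time ratio is $O(n^{2/3})$, and for negative cycle deletion, temporal separators and depth reduction of acyclic digraphs, all with polynomially bounded lengths or times.
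\end{abstract}

\paragraph{Mathematics Subject Classification (MSC2020):} 90C11, 90C27, 68W25, 90B35

\section{Introduction}
\label{sec:intro}

An operator who introduces a periodic timetable would like to know how much passenger time a better timetable could still save. In the \emph{Periodic Event Scheduling Problem} (PESP) of \citet{SU89}, this amounts to bounding the minimum weighted slack from below. Such bounds are usually derived from cutting planes attached to single cycles of the event network: the cycle inequalities of \citet{Odijk94}, the change-cycle inequalities of \citet{Nachtigall96}, and the flip inequalities of \citet{LL20}, which contain both. \citet{LS08} studied cuts that combine several cycles.

\citet{LM23} proved that the flip inequalities describe exactly the split closure \citep{CKS90} of the cycle-based formulation, and that the usual reformulations do not strengthen this closure. In their experiments, split cuts left an average gap of about $41\,\%$ on the benchmark library PESPlib, and a gap persisted on small subinstances where the closure could be optimized over completely. They concluded that cuts of a different kind are required. This leaves two questions. How weak can the split closure be? And is there a relaxation of subexponential size that is provably much stronger on all networks?

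Feasibility of PESP is NP-complete \citep{Odijk94}, so an approximation guarantee needs some restriction on the instances. The basic case is that all activities are \emph{free}, as passenger transfers are. Then every timetable is feasible and the whole difficulty lies in the objective. We know of no earlier approximation guarantee for the weighted slack with general period time, even in this case. The results of \citet{Liebchen05} concern a different objective, the number of satisfied constraints.

We answer the first question in Theorems~\ref{thm:split-upper} and~\ref{thm:split-lower}: On free instances with $n$ events, the worst-case integrality ratio of the split closure is $\Theta(n)$. The lower bound holds for series-parallel networks with unit weights and period time $T=n^3$.

Our main result answers the second question (Theorem~\ref{thm:pesp}). We consider the hierarchy of \citet{SA90} in time-indexed variables, whose third level implies all split cuts. With $N=nT$, we obtain the following integrality ratios for every fixed $\varepsilon>0$:
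\begin{center}
\begin{tabular}{l|ccc}
level $r$ & $O_\varepsilon(\log N)$ & $O(\log^2 N)$ & $O_\varepsilon(N^{\varepsilon})$\\ \hline
ratio & $O_\varepsilon(N^{\varepsilon})$ & $N^{o(1)}$ & $(\log N)^{O(1/\varepsilon)}$
\end{tabular}
\end{center}
Each ratio is achieved by a deterministic algorithm running in time $N^{O(r)}$, up to a factor polynomial in the input length. The theorem also covers networks whose non-free activities form a forest, as the driving and dwelling activities of separate lines do. In that case the ratio contains an unavoidable factor that depends on the weights.

The core of the proof is not specific to timetabling. Theorem~\ref{thm:monotone} establishes the same trade-off for minimizing the weight of violated constraints in any system of the form $x_j\ge f(x_i)$ with non-decreasing functions $f$. Here $N$ is the sum of the domain sizes. Feasibility of such systems is easy to decide \citep[cf.][]{HN94}. For a fixed domain, linear programming gives a constant-factor approximation \citep{KOTYZ12}, but the factor grows at least linearly with the domain size.

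The best-studied special case with a large domain is the minimum \emph{length-bounded cut} problem. \citet{Baier10} gave polynomial-time algorithms with ratio $O(n^{2/3})$ for edge cuts and $O(\sqrt n)$ for vertex cuts, and matching gaps for the natural linear program. To our knowledge, no better ratios have been published for general graphs, even in quasi-polynomial time. \citet{Lee17} excluded constant ratios under the Unique Games Conjecture. We obtain the ratio $n^{o(1)}$ in quasi-polynomial time, in directed and undirected graphs and without relaxing the length bound (Corollary~\ref{cor:applications}).

Our rounding alternates between conditioning and decomposition, in the spirit of the subexponential algorithms of \citet{ABS15}. The conditioning step is the global correlation argument of \citet{BRS11} and \citet{RT12}, which \citet{HST20} applied to the Sherali--Adams hierarchy. The decomposition uses region growing with size-dependent radii, an idea of \citet{Seymour95}. It cannot discard the constraints between regions, since their weight may be far larger than the LP value. The new ingredients avoid this. We force a fractional solution between two of its own quantiles at a cost independent of the instance size (Lemma~\ref{lem:confine}). This allows us to solve overlapping regions independently and to combine the solutions by a pointwise maximum (Lemma~\ref{lem:decompose}).

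Section~\ref{sec:pesp} introduces the problem and the relaxations, and Section~\ref{sec:split} determines the gap of the split closure. The rounding theorem is proved in Section~\ref{sec:monotone}. It is applied to timetabling in Section~\ref{sec:timetabling} and to cut problems in Section~\ref{sec:applications}. Section~\ref{sec:conclusion} discusses limitations and open questions.

\section{Periodic Event Scheduling and Its Relaxations}
\label{sec:pesp}

Logarithms are to base $2$. We write $\Z_T\coloneqq\{0,\dots,T-1\}$, denote by $[t]_T\in[0,T)$ the residue of $t$ modulo $T$, and by $\|t\|$ the distance from $t$ to $T\Z$.

\subsection{Problem Definition}

A PESP instance $I=(G,T,\ell,u,w)$ consists of a weakly connected loopless digraph $G=(V,A)$ with $n\ge2$ vertices, a period time $T\ge 2$, bounds $\ell,u\in\Z^A$ with $0\le u-\ell\le T-1$, and weights $w\in\mathbb Q^A_{\ge0}$. Vertices are also called \emph{events} and arcs \emph{activities}. Parallel arcs are allowed.

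\begin{definition}
A \emph{timetable} is a vector $\pi\in\Z_T^V$. Its \emph{slack} on $a=(i,j)\in A$ is
\[ y_a(\pi)\coloneqq[\pi_j-\pi_i-\ell_a]_T, \]
and $\pi$ is \emph{feasible} if $y(\pi)\le u-\ell$. We denote by $\opt(I)$ the minimum of $w^\top y(\pi)$ over all feasible timetables. An arc $a$ is \emph{free} if $u_a-\ell_a=T-1$, and $I$ is \emph{free} if all its arcs are.
\end{definition}

By total unimodularity, real event times would lead to the same optimum. If $\ell\ge0$, every ratio proved for the weighted slack also holds for the total travel time $w^\top(\ell+y(\pi))$.

\subsection{The Split Closure}

In the cycle-based mixed-integer formulation of PESP, all variables are affine functions of the slack vector. We therefore regard its split closure $\Psplit$ as a subset of the box $0\le y\le u-\ell$, and set $\lp_{\mathrm{split}}(I)\coloneqq\min\{w^\top y\mid y\in\Psplit\}$.

Let $\gamma\in\{-1,0,1\}^A$ be a simple oriented cycle with forward arcs $\gamma^+$ and backward arcs $\gamma^-$. For a subset $F$ of its arcs put
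\[ \alpha\coloneqq\Big[-\gamma^\top\ell-\sum_{a\in F}\gamma_a(u_a-\ell_a)\Big]_T . \]
Write $\bar y\coloneqq u-\ell-y$, $y(X)\coloneqq\sum_{a\in X}y_a$ for an arc set $X$, and $y(\gamma)\coloneqq y(\gamma^+\cup\gamma^-)$. If $\alpha\ne0$, the \emph{flip inequality} for $(\gamma,F)$ is
\begin{equation}
\label{eq:flip}
\frac{y(\gamma^+\setminus F)+\bar y(\gamma^-\cap F)}{\alpha}+\frac{y(\gamma^-\setminus F)+\bar y(\gamma^+\cap F)}{T-\alpha}\ge1 .
\end{equation}
It does not depend on the orientation of $\gamma$, and it holds for the slack of every timetable that is feasible on the arcs of $\gamma$ \citep{LL20}.

\begin{theorem}[{\citealp[Theorems 3.1 and 4.2]{LM23}}]
\label{thm:LM}
$\Psplit$ consists of all $y$ with $0\le y\le u-\ell$ that satisfy every inequality \eqref{eq:flip}.
\end{theorem}

\subsection{Local Distributions}

Let $(D_v)_{v\in V}$ be non-empty finite sets and $N\coloneqq\sum_v|D_v|$.

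\begin{definition}
An \emph{$r$-local distribution} $\nu$ assigns to each $S\subseteq V$ with $|S|\le r$ a probability distribution $\nu^S$ on $\prod_{v\in S}D_v$, such that $\nu^{S'}$ is the marginal of $\nu^S$ whenever $S'\subseteq S$.
\end{definition}

The $r$-local distributions are the feasible points of a linear program of size $N^{O(r)}$, the Sherali--Adams relaxation of level $r$. Probabilities $\nu(\cdot)$ and expectations $\E_\nu$ that involve at most $r$ variables are well-defined. Conditioning on an event of positive probability that involves one variable yields an $(r-1)$-local distribution.

For a PESP instance and $r\ge2$, take $D_v=\Z_T$ and define
\[ \mathcal P_r\coloneqq\big\{(\E_\nu\, y_a(\pi))_{a\in A}\ \big|\ \nu\text{ is $r$-local and }\nu(y_a(\pi)\le u_a-\ell_a)=1\text{ for all }a\in A\big\}. \]
This polytope contains the slack of each feasible timetable. Hence $\lp_r(I)\coloneqq\min\{w^\top y\mid y\in\mathcal P_r\}$ is a lower bound on $\opt(I)$.

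\begin{lemma}
\label{lem:level-three}
$\mathcal P_r\subseteq\Psplit$ for all $r\ge3$.
\end{lemma}
\begin{proof}
Let $\nu$ define $y\in\mathcal P_r$, and let $\gamma$ be a simple cycle with vertex sequence $v_1,\dots,v_k$. Draw $(\pi_{v_1},\pi_{v_2})$ from $\nu$. For $i=3,\dots,k$, draw $\pi_{v_i}$ from $\nu^{\{v_1,v_{i-1},v_i\}}$ conditioned on the values $\pi_{v_1}$ and $\pi_{v_{i-1}}$. By induction, each of these triples is distributed according to $\nu$. On the arcs of $\gamma$, the vector $y$ is thus a convex combination of feasible slack vectors. It therefore satisfies \eqref{eq:flip}, and Theorem~\ref{thm:LM} applies.
\end{proof}

We will also need region growing in its standard form.

\begin{lemma}[\citealp{GVY96}]
\label{lem:region}
Let $y\in\mathbb Q^A_{\ge0}$ and $R>0$, and measure distances in the undirected graph underlying $G$ with lengths $y$. In polynomial time one can partition $V$ into clusters, each lying within distance $R$ of a center, such that the arcs between different clusters have total weight $O(R^{-1}\log n)\cdot w^\top y$.
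\end{lemma}

\section{The Gap of the Split Closure}
\label{sec:split}

\subsection{Upper Bounds}

\begin{theorem}
\label{thm:split-upper}
Every free instance satisfies $\opt(I)\le\min\{8n,\,O(T\log n)\}\cdot\lp_{\mathrm{split}}(I)$.
\end{theorem}
\begin{proof}
Let $y$ be an optimal vertex of $\Psplit$ and $A'\coloneqq\{a\in A\mid y_a<T/(8n)\}$. For a simple oriented cycle $\gamma$ in $A'$, let $\rho(\gamma)\in(-T/2,T/2]$ be congruent to $-\gamma^\top\ell$ modulo $T$. If $\rho(\gamma)\ne0$, then \eqref{eq:flip} with $F=\emptyset$ gives $\alpha\le2y(\gamma^+)$ or $T-\alpha\le 2y(\gamma^-)$. Since $y(\gamma)<T/8$, we have in all cases
\begin{equation}
\label{eq:rho}
|\rho(\gamma)|<T/4\quad\text{and}\quad\rho(\gamma)\le2y(\gamma^+).
\end{equation}

Fix a maximal spanning forest of $(V,A')$. Adding multiples of $T$ to the bounds of the co-forest arcs, we may assume $\rho(\gamma)=-\gamma^\top\ell$ for all fundamental cycles. This identity extends to all simple cycles $\gamma$ in $A'$ by induction on the number $k$ of their co-forest arcs. Indeed, if $k\ge2$, removing these arcs splits $\gamma$ into $k$ components. A shortest forest path joining two different components is internally disjoint from $\gamma$. It decomposes $\gamma=\gamma_1+\gamma_2$ into simple cycles with fewer co-forest arcs. So $-\gamma^\top\ell=\rho(\gamma_1)+\rho(\gamma_2)$ has absolute value below $T/2$ and equals $\rho(\gamma)$.

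Now \eqref{eq:rho} says that $\gamma^\top\ell+2y(\gamma^+)\ge0$ for all simple oriented cycles in $A'$. This is the negative cycle criterion for the existence of $\pi\in\mathbb R^V$ with $0\le\pi_j-\pi_i-\ell_a\le2y_a$ for all $a=(i,j)\in A'$. By total unimodularity, some timetable has weighted slack at most $2\sum_{a\in A'}w_ay_a$ on $A'$. Any other arc has slack below $T\le 8ny_a$. This proves the first bound.

For the second bound, apply Lemma~\ref{lem:region} with $R=1/4$. Give the events of each cluster the times that result from zero slack on a shortest path tree rooted at its center. An arc $a$ inside the cluster with $y_a<1/2$ is a tree arc or closes a fundamental cycle with $y(\gamma)<1$. In the latter case \eqref{eq:flip} forces $\gamma^\top\ell\in T\Z$. So $a$ gets slack zero. The remaining arcs have total weight $O(\log n)\cdot w^\top y$ and slack below $T$.
\end{proof}

\subsection{A Linear Lower Bound}

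The following construction is modeled on the series-parallel gap instances for length-bounded cuts of \citet{Baier10}.

\begin{theorem}
\label{thm:split-lower}
For every $n\ge6$ there is a free instance $I$ on a series-parallel graph with $n$ events, unit weights and $T=n^3$ such that $\opt(I)\ge\frac n6\lp_{\mathrm{split}}(I)>0$.
\end{theorem}
\begin{proof}
Let $V=\Z/n\Z$. For each $i\in V$ and each \emph{type} $k\in\{0,\dots,n-1\}$, introduce a free arc from $i$ to $i+1$ with lower bound $1-k$ and weight $1$.

Given a timetable, let $d_i\in(-n,T-n]$ be congruent to $\pi_{i+1}-\pi_i-1$ modulo $T$. The arcs from $i$ to $i+1$ have the slacks $[d_i+k]_T$. Their sum is at least $nd_i$ if $d_i\ge0$, and at least $(T-n)|d_i|$ if $d_i<0$. As $\sum_id_i\equiv-n \bmod T$, we have $\sum_id_i\le-n$ or $\sum_id_i\ge T-n$. In both cases the total slack is at least $n(T-n)$. In particular, $\lp_{\mathrm{split}}(I)>0$ by Theorem~\ref{thm:split-upper}.

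Put $y_a\coloneqq2n^2$ on the arcs of types $0$ and $1$, and $y_a\coloneqq n$ on all others. Then $w^\top y\le5n^3$, and $n(T-n)/(5n^3)\ge n/6$. It remains to verify \eqref{eq:flip}.

Suppose first that $\gamma$ consists of two parallel arcs of types $k$ and $k+d$, where $0<d<n$. Their slacks can take the values $(0,d)$, $(T-d,0)$ and $(T-1-d,T-1)$. The triangle spanned by these points contains every $(s,s')$ with $d\le s'\le s\le T-1-d$, and hence the restriction of $y$ to the two arcs. So all flip inequalities for $\gamma$ hold.

Any other simple cycle consists, up to orientation, of $n$ forward arcs of types $k_1,\dots,k_n$. Here $\alpha=[t]_T$ with $t\coloneqq\sum_ik_i-n+|F|$. Since $n\ge6$, we have $\bar y_a\ge\frac35(T-1)$ for all $a$, which settles the case $|F|\ge2$. Let $|F|\le1$, so that $-n\le t\le(n-1)^2$.
\begin{itemize}
\item If $t>0$, then $y(\gamma^+\setminus F)\ge n(n-1)\ge\alpha$.
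\item If $t<0$ and $|F|=1$, then $\bar y(F)\ge n\ge T-\alpha$.
\item If $t<0$ and $F=\emptyset$, then $\sum_ik_i<n$. More than $n/2$ of the arcs have type $0$ or $1$, and $y(\gamma^+)\ge n^3>\alpha$. \qedhere
\end{itemize}
\end{proof}

\section{Rounding Monotone Systems}
\label{sec:monotone}

In this section there is no periodicity. We return to timetabling in Section~\ref{sec:timetabling}.

\subsection{The Rounding Theorem}

\begin{definition}
A \emph{monotone system} $\M$ consists of variables $v\in V$, whose domains $D_v$ are non-empty finite intervals of integers, and of constraints $e=(i,j,f)$ with weights $w_e\in\mathbb Q_{\ge0}$. Here $i,j\in V$ may coincide, and $f\colon D_i\to\Z\cup\{\pm\infty\}$ is non-decreasing. We call $i$ the \emph{tail} of $e$. An assignment $x\in\prod_vD_v$ \emph{satisfies} $e$ if $x_j\ge f(x_i)$, and $\cost(x)$ is the total weight of the violated constraints. The \emph{size} of $\M$ is $N\coloneqq\sum_v|D_v|$.
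\end{definition}

For an $r$-local distribution $\nu$ with $r\ge2$, let $\cost(\nu)\coloneqq\sum_ew_e\,\nu(e\text{ is violated})$. Let $\lp_r(\M)$ be the minimum cost of an $r$-local distribution. This value is non-decreasing in $r$ and at most the minimum cost of an assignment. For an integer $B\ge4$ define
\[ r_B(N)\coloneqq2B+(64B+1)\lfloor\log_BN\rfloor . \]

\begin{theorem}
\label{thm:monotone}
There are numbers $\varepsilon_B=O(\log\log B/\log B)$, $B\ge4$, with the following property. For every monotone system $\M$ of size $N$ and $r=r_B(N)$, there is an assignment $x$ with
\[ \cost(x)\le N^{\varepsilon_B}\cdot\lp_r(\M). \]
It can be computed deterministically in time $N^{O(r)}$, up to a factor polynomial in the input length.
\end{theorem}

\begin{remark}
\label{rem:choices}
Fix $\varepsilon>0$. A sufficiently large constant $B$ gives the ratio $N^\varepsilon$ at level $O(\log N)$. For large $N$, the choice $B=\lceil\log N\rceil$ gives the ratio $N^{O(\log\log\log N/\log\log N)}$ at level $O(\log^2N)$, and $B=\lceil N^\varepsilon\rceil$ gives the ratio $(\log N)^{O(1/\varepsilon)}$ at level $O(N^\varepsilon/\varepsilon)$.
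\end{remark}

We will use that monotone constraints are preserved by order statistics: If $x^1,\dots,x^b$ all satisfy $e=(i,j,f)$, then so does the vector whose entry at $v$ is the $p$-th smallest of $x^1_v,\dots,x^b_v$. Indeed, the $p$-th smallest of the numbers $x^k_j$ is at least the $p$-th smallest of the numbers $f(x^k_i)$, and $f$ commutes with taking the $p$-th smallest element. In particular, $e$ is preserved by the coordinatewise median $\med$ of three vectors.

For a local distribution $\nu$ and $0<\theta<1$, the \emph{$\theta$-quantile} of a variable $v$ is
\[ q_\theta(v)\coloneqq\min\{t\in D_v\mid\nu(x_v\le t)\ge\theta\}. \]
It satisfies $\nu(x_v<q_\theta(v))<\theta\le\nu(x_v\le q_\theta(v))$.

\subsection{Confinement Between Quantiles}

An order statistic of $b$ independent samples lies between two given quantiles with high probability, and it increases violation probabilities by a factor of at most $b$. We need it to lie there with probability one, at a bounded cost. To this end we use ever larger batches of samples, arranged so that late batches rarely change the outcome.

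\begin{lemma}[Confinement]
\label{lem:confine}
There is an absolute constant $C_1\ge1$ with the following property. Let $\nu$ be $r$-local with $r\ge2$ and quantiles $q$. Let $0<\theta^-<\theta^+<1$ and $\eta\coloneqq\theta^+-\theta^-$. Then there is an $r$-local distribution $\nu'$ such that
\begin{enumerate}[\normalfont(a)]
\item $\nu'\big(q_{\theta^-}(v)\le x_v\le q_{\theta^+}(v)\big)=1$ for every variable $v$,
\item $\nu'(e\text{ is violated})\le C_1\eta^{-3}\,\nu(e\text{ is violated})$ for every constraint $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta\coloneqq(\theta^-+\theta^+)/2$ and $s_k\coloneqq\frac\eta2(1-2^{-k})$ for $k\ge0$. For $k\ge1$ put
\[ g_k\coloneqq\frac{s_k-s_{k-1}}2=\eta2^{-k-2}\le\frac18\qquad\text{and}\qquad b_k\coloneqq\lceil g_k^{-3}\rceil . \]
Fix $S\subseteq V$ with $|S|\le r$. For each $k\ge1$ draw a batch of $b_k$ samples from $\nu^S$, all samples being independent. Let $\lambda^{k,-}\le\lambda^{k,+}$ be the coordinatewise order statistics of batch $k$ with ranks $\lceil b_k(\theta-s_{k-1}-g_k)\rceil$ and $\lceil b_k(\theta+s_{k-1}+g_k)\rceil$. Define
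\[ x^1\coloneqq\lambda^{1,-}\qquad\text{and}\qquad x^k\coloneqq\med(\lambda^{k,-},x^{k-1},\lambda^{k,+})\quad\text{for }k\ge2 . \]
Then $\lambda^{k,-}\le x^k\le\lambda^{k,+}$ for all $k$. Call batch $k$ \emph{good at $v$} if
\begin{equation}
\label{eq:good}
q_{\theta-s_k}(v)\le\lambda^{k,-}_v\le q_{\theta-s_{k-1}}(v)\quad\text{and}\quad q_{\theta+s_{k-1}}(v)\le\lambda_v^{k,+}\le q_{\theta+s_k}(v).
\end{equation}

We first bound the probability that \eqref{eq:good} fails. Consider the order statistic of rank $\lceil b_k\vartheta\rceil$ at $v$. If it is below $q_{\vartheta-g_k}(v)$, then at least $b_k\vartheta$ samples are below that quantile. If it is above $q_{\vartheta+g_k}(v)$, then fewer than $b_k\vartheta$ samples are at most that quantile. In either case a sum of $b_k$ independent indicators deviates from its mean by at least $b_kg_k$ in a prescribed direction. Fixing the value of one sample changes the mean by at most $1\le b_kg_k/2$. Hoeffding's inequality therefore gives
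\begin{equation}
\label{eq:bad}
\Pr(\text{batch $k$ is not good at }v)\le4\exp(-b_kg_k^2/2)\le4\exp(-1/(2g_k)),
\end{equation}
also when conditioned on the value of any one sample.

If the batches $k-1$ and $k$ are both good at $v$, then
\[ \lambda^{k,-}_v\le q_{\theta-s_{k-1}}(v)\le x_v^{k-1}\le q_{\theta+s_{k-1}}(v)\le\lambda_v^{k,+}, \]
so $x^k_v=x^{k-1}_v$. By \eqref{eq:bad} and the Borel--Cantelli lemma, the sequence $(x^k)$ is almost surely eventually constant, and its limit obeys the bounds in (a). Let $\nu'^S$ be the distribution of the limit. The construction applies one fixed rule to each coordinate separately, so these distributions are consistent under taking marginals.

For (b), let $e=(i,j,f)$, $S=\{i,j\}$ and $p\coloneqq\nu(e\text{ is violated})$. Suppose that the limit violates $e$, and let $k$ be the first index such that $x^k$ violates $e$. Then some sample of batch $k$ violates $e$, because order statistics and medians preserve $e$. If $k\ge2$, then moreover $x^k\ne x^{k-1}$, so one of the batches $k-1$, $k$ fails to be good at $i$ or at $j$. We take a union bound over $k$ and the violating sample, and apply \eqref{eq:bad} conditioned on that sample. Since $g_{k-1}=2g_k$, we get
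\[ \nu'(e\text{ is violated})\le p\Big(b_1+\sum_{k\ge2}16\,b_k\exp(-1/(4g_k))\Big). \]
Here $b_1=O(\eta^{-3})$. The function $g^{-4}\exp(-1/(4g))$ is bounded for $g>0$, so the sum is $O(\sum_kg_k)=O(1)$.
\end{proof}

\subsection{Removing Global Correlation}

For a local distribution $\nu$, let $m_v\coloneqq q_{1/2}(v)$ be the median of $v$. For $c\in V$, let $\nu_c$ be $\nu$ conditioned on $x_c\ge m_c$. This event has probability at least $1/2$, so
\begin{equation}
\label{eq:factor-two}
\nu_c(X)\le2\nu(X)
\end{equation}
for every event $X$ on which $\nu_c$ is defined. The set
\[ K_c(\nu)\coloneqq\{(v,t)\mid v\in V,\ t\in D_v,\ t\ge m_v,\ \nu_c(x_v\le t)<1/4\} \]
collects thresholds that this conditioning affects strongly: We have $\nu(x_v\le t)\ge1/2$ for each $(v,t)\in K_c(\nu)$.

\begin{lemma}[cf.\ \citealp{BRS11,RT12}]
\label{lem:condition}
Let $\nu$ be $r$-local with $r\ge64B+2$. By repeated conditioning one can compute an $(r-64B)$-local distribution $\nu'$ with $\cost(\nu')\le2\cost(\nu)$ and $|K_c(\nu')|\le N/(4B)$ for all $c\in V$.
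\end{lemma}
\begin{proof}
We start with $\nu'=\nu$ and use the potential
\[ \Psi(\nu')\coloneqq\frac{\cost(\nu')}{\cost(\nu)}+\frac4N\sum_{v\in V}\sum_{t\in D_v}\nu'(x_v\le t)\,\nu'(x_v>t). \]
If $\cost(\nu)=0$, then all conditionings have cost zero, and we omit the first term. We have $\Psi\ge0$ and $\Psi(\nu)\le2$.

Suppose that $|K_c(\nu')|>N/(4B)$ for some $c$, medians being taken with respect to $\nu'$. Condition $\nu'$ on $x_c\ge m_c$ or on its complement, choosing each event with its probability. The expected cost stays the same. A probability $p=\nu'(x_v\le t)$ becomes a random variable $P$ with mean $p$, and $\E[P(1-P)]=p(1-p)-\Var P$. For $(v,t)\in K_c(\nu')$ we have $\Var P\ge\frac12(\frac14)^2=\frac1{32}$. So one of the two outcomes decreases $\Psi$ by more than $1/(32B)$, and we continue with that outcome. The process stops after fewer than $64B$ steps, and $\Psi(\nu')\le2$ gives the cost bound.
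\end{proof}

\subsection{Decomposition into Overlapping Subsystems}

The medians $m_v$ may violate many constraints. For each variable $c$, we repair the constraints with tail $c$ by raising other variables, which may force us to raise further ones. Confining $\nu_c$ will show that a cheap fractional repair exists that crosses only thresholds in $K_c(\nu)$.

\begin{lemma}[Decomposition]
\label{lem:decompose}
There is an absolute constant $C_2\ge1$ with the following property. Let $\M$ have size $N\ge2B$, and let $\nu$ be $r$-local with $r\ge3$ and $|K_c(\nu)|\le N/(4B)$ for all $c$. Then one can compute in polynomial time a set $Z\subseteq V$ and monotone systems $\M_c$, $c\in Z$, such that:
\begin{enumerate}[\normalfont(a)]
\item The size $N_c$ of $\M_c$ is at most $N/B$.
\item Any assignments $x^c$ for the systems $\M_c$ can be combined in polynomial time into an assignment $x$ for $\M$ with $\cost(x)\le\sum_{c\in Z}\cost(x^c)$.
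\item $\displaystyle\sum_{c\in Z}\frac{\lp_{r-1}(\M_c)}{\log^8(N/N_c)}\le C_2\cost(\nu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cost_v$ be the contribution of the constraints with tail $v$ to $\cost(\nu)$. Define
\[ \vol(v)\coloneqq\frac{|D_v|}{2N}+\frac{\cost_v}{2\cost(\nu)}, \]
omitting the second term if $\cost(\nu)=0$, and extend $\vol$ additively to sets. Then $\vol(V)\le1$. Put $\vartheta_k\coloneqq1/(4(k+1))$ for $k\ge0$.

\emph{Construction.} We maintain a \emph{height} $h_v\in D_v$ for each variable, initially $h_v\coloneqq m_v$. We go through the variables $c\in V$ in any order and skip $c$ if $h_c>m_c$. Otherwise we add $c$ to $Z$ and proceed as follows.

Let $q$ denote the quantiles of $\nu_c$, and let
\[ S(\theta)\coloneqq\{c\}\cup\{v\in V\mid q_\theta(v)>h_v\}. \]
These sets shrink as $\theta$ decreases, and they all have volume at least $\vol(c)>0$. So there is a smallest $k\ge0$ with $\vol(S(\vartheta_{k+1}))\ge\frac12\vol(S(\vartheta_k))$. Set $V_c\coloneqq S(\vartheta_k)$ and $V_c^\circ\coloneqq S(\vartheta_{k+1})$. By the choice of $k$,
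\begin{equation}
\label{eq:volume}
\vol(V_c)\le2^{-k}\qquad\text{and}\qquad\vol(V_c)\le2\vol(V_c^\circ).
\end{equation}
Further set
\[ \theta^+\coloneqq\vartheta_k,\qquad\theta^-\coloneqq\frac{\vartheta_k+\vartheta_{k+1}}2,\qquad\eta_c\coloneqq\theta^+-\theta^-=\frac1{8(k+1)(k+2)} . \]

The system $\M_c$ has the variables $v\in V_c$ with domains
\[ D^c_v\coloneqq\big\{\max(h_v,q_{\theta^-}(v)),\dots,\max(h_v,q_{\theta^+}(v))\big\}\subseteq D_v. \]
For each constraint $e=(i,j,f)$ of $\M$ with $i\in V_c$, define the non-decreasing function
\[ f^c(t)\coloneqq\begin{cases}f(t)&\text{if }t>h_i\text{ or }i=c,\\-\infty&\text{otherwise.}\end{cases} \]
Then $\M_c$ receives a constraint $e^c$ of weight $w_e$, namely
\[ x_j\ge f^c(x_i)\quad\text{if }j\in V_c,\qquad\qquad h_j\ge f^c(x_i)\quad\text{if }j\notin V_c. \]
The second kind is a monotone constraint $(i,i,f')$ in which $f'$ takes only the values $\pm\infty$. Finally, we update $h_v\coloneqq\min D_v^c$ for all $v\in V_c$. Below, in statements about a fixed $c$, the heights are those before this update.

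\emph{Proof of (a).} Let $v\in V_c$ with $q_{\theta^+}(v)>h_v$. Every $t$ with $h_v\le t<q_{\theta^+}(v)$ satisfies $t\ge m_v$ and $\nu_c(x_v\le t)<\theta^+\le1/4$, so $(v,t)\in K_c(\nu)$. The size of $D^c_v$ is at most twice the number of these $t$. The only other possible variable is $c$, whose domain then has one element. Hence $N_c\le1+2|K_c(\nu)|\le N/B$.

\emph{Proof of (b).} Let $x_v$ be the maximum of $m_v$ and all $x^c_v$ with $v\in V_c$. At any moment of the construction, $h_v$ equals $m_v$ or the lower end of an earlier domain $D^{c'}_v$. In the latter case $h_v\le x_v^{c'}$. In particular, $h_v\le x_v$ throughout.

Let $e=(i,j,f)$. If $x_i>m_i$, let $c$ be the first element of $Z$ with $i\in V_c$ and $x^c_i=x_i$. Then $h_i<x_i$ when $c$ is processed. If $x_i=m_i$, then $h_i$ never increases, so $i\in Z$. In this case we take $c=i$ and again have $x^c_i=x_i$. In both cases $f^c(x^c_i)=f(x_i)$. If $x^c$ satisfies $e^c$, then $f(x_i)$ is at most $x^c_j$ or $h_j$, and therefore at most $x_j$. Thus every constraint violated by $x$ has a violated copy in some subsystem.

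\emph{Proof of (c).} Fix $c\in Z$. Apply Lemma~\ref{lem:confine} to the $(r-1)$-local distribution $\nu_c$ with $\theta^-$ and $\theta^+$, and denote the variables of the resulting local distribution by $\xi_v$. Then $\hat\xi_v\coloneqq\max(h_v,\xi_v)\in D^c_v$ defines an $(r-1)$-local distribution for $\M_c$.

Suppose that $\xi$ satisfies $e=(i,j,f)$, where $i\in V_c$. We claim that $\hat\xi$ satisfies $e^c$. If $\hat\xi_i>h_i$, then $\hat\xi_i=\xi_i$. The same holds if $i=c$, since $\xi_c\ge q_{\theta^-}(c)\ge m_c=h_c$. In all other cases $f^c(\hat\xi_i)=-\infty$. So always $f^c(\hat\xi_i)\le\xi_j$. Moreover, $\xi_j\le\hat\xi_j$ if $j\in V_c$, and $\xi_j\le q_{\theta^+}(j)\le h_j$ if $j\notin V_c$. This proves the claim. Together with \eqref{eq:factor-two} and \eqref{eq:volume}, it gives
\begin{equation}
\label{eq:subcost}
\lp_{r-1}(\M_c)\le2C_1\eta_c^{-3}\sum_{v\in V_c}\cost_v\le8C_1\eta_c^{-3}\vol(V_c^\circ)\cost(\nu).
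\end{equation}

Next we bound the overlap of the sets $V_c^\circ$. For $v\in V_c^\circ\setminus\{c\}$ we have $\nu_c(x_v\le h_v)<\vartheta_{k+1}=\theta^--\eta_c$. By \eqref{eq:factor-two},
\[ \nu\big(h_v<x_v\le q_{\theta^-}(v)\big)\ge\tfrac12\,\nu_c\big(h_v<x_v\le q_{\theta^-}(v)\big)\ge\eta_c/2 . \]
The update then raises $h_v$ to $q_{\theta^-}(v)$. For fixed $v$ and varying $c$, these events are therefore disjoint. They are all contained in the event $x_v>m_v$, which has probability at most $1/2$. Including a possible term for $c=v$, we obtain $\sum_{c:\,v\in V_c^\circ}\eta_c\le2$. Hence $\sum_c\eta_c\vol(V_c^\circ)\le2$, and \eqref{eq:subcost} yields
\[ \sum_{c\in Z}\eta_c^4\,\lp_{r-1}(\M_c)\le16C_1\cost(\nu). \]

Finally, $N_c\le2N\vol(V_c)\le2^{1-k}N$ by \eqref{eq:volume}. With $L\coloneqq\log(N/N_c)\ge\log B\ge2$, this means $k\le L+1$. Therefore $1/\eta_c\le8(L+2)(L+3)\le40L^2$, and (c) holds with $C_2\coloneqq16\cdot40^4\,C_1$.
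\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Define
\[ \varepsilon_B\coloneqq\sup_{z\ge B}\frac{\log(2C_2\log^8z)}{\log z}=O\Big(\frac{\log\log B}{\log B}\Big), \]
so that $z^{\varepsilon_B}\ge2C_2\log^8z$ for all $z\ge B$. We use induction on $N$.

If $N<2B$, then $|V|\le r$, and every $r$-local distribution comes from a distribution over assignments. An optimal assignment thus has cost $\lp_r(\M)$. We find one by enumeration.

If $N\ge2B$, then $r\ge66B+1$. We compute an optimal $r$-local distribution, apply Lemma~\ref{lem:condition} to obtain $\nu'$, and apply Lemma~\ref{lem:decompose} to $\nu'$. Put $r'\coloneqq r-64B-1$. Since $N_c\le N/B$, we have $r_B(N_c)\le r'$. By induction there are assignments $x^c$ with $\cost(x^c)\le N_c^{\varepsilon_B}\lp_{r'}(\M_c)$. Their combination $x$ satisfies
\[ \cost(x)\le N^{\varepsilon_B}\sum_{c\in Z}\frac{\lp_{r'}(\M_c)}{2C_2\log^8(N/N_c)}\le N^{\varepsilon_B}\,\frac{\cost(\nu')}2\le N^{\varepsilon_B}\lp_r(\M). \]

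Each recursive call solves its own linear program of size $N^{O(r)}$, whose weights are taken from the input. The distribution of Lemma~\ref{lem:confine} serves only to bound the values of these programs and is never computed. The recursion has depth at most $\log_BN\le r$ and branches at most $N$ ways, which gives the running time.
\end{proof}

\section{Approximating Periodic Timetables}
\label{sec:timetabling}

\subsection{The Main Theorem}

\begin{definition}
Suppose that the non-free arcs of $I$ form a forest in the underlying undirected graph. For a non-free arc $a$, let $W_a$ be the total weight of the free arcs with at least one endpoint in the tree containing $a$. For $\kappa\ge1$, we call $I$ a \emph{$\kappa$-forest instance} if $W_a\le\kappa w_a$ for all non-free arcs $a$.
\end{definition}

Free instances are $1$-forest instances. If the trees are lines and the weights are passenger numbers, then $\kappa$ compares the transfer volume of a line with the loads of its own activities.

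\begin{theorem}
\label{thm:pesp}
Let $I$ be a $\kappa$-forest instance, $B\ge4$ and $r=r_B(nT)$. Then there is a feasible timetable $\pi$ with
\[ \lp_r(I)\le\opt(I)\le w^\top y(\pi)\le O(\kappa\log n)\cdot(nT)^{\varepsilon_B}\cdot\lp_r(I). \]
It can be computed deterministically in time $(nT)^{O(r)}$, up to a factor polynomial in the input length. In particular, on free instances, level $O(\log^2(nT))$ has integrality ratio $(nT)^{o(1)}$.
\end{theorem}

The other two ratios stated in the introduction follow from Remark~\ref{rem:choices} as well. To apply Theorem~\ref{thm:monotone}, we cut the cyclic domain $\Z_T$ of each event open into an interval. The cut points of adjacent events must nearly agree, and we choose them first.

\subsection{A Reference Timetable}

The next lemma reads event times off the arguments of complex numbers, as is common in angular synchronization \citep{Singer11}.

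\begin{lemma}
\label{lem:reference}
Let $\nu$ be a $3$-local distribution on timetables, and let $y_a\coloneqq\E_\nu\,y_a(\pi)$. One can compute in polynomial time a vector $\tau\in\Z^V$ with
\[ \sum_{a=(i,j)\in A}w_a\|\tau_j-\tau_i-\ell_a\|\le O(\log n)\cdot w^\top y . \]
\end{lemma}
\begin{proof}
Let $\omega(t)$ be the complex number of modulus $1$ whose argument is the fraction $t/T$ of a full turn. Then $4\|t\|/T\le|\omega(t)-1|\le7\|t\|/T$. Put $\zeta_{cv}\coloneqq\E_\nu\,\omega(\pi_v-\pi_c)$. For every $c\in V$ and every arc $a=(i,j)$, the distribution on $\{c,i,j\}$ shows that
\begin{equation}
\label{eq:zeta}
|\zeta_{cj}-\omega(\ell_a)\zeta_{ci}|\le\E_\nu|\omega(y_a(\pi))-1|\le7y_a/T .
\end{equation}

Apply Lemma~\ref{lem:region} with $R=T/14$, and let $v$ belong to a cluster with center $c$. Since $\zeta_{cc}=1$, applying \eqref{eq:zeta} along a shortest path gives $|\zeta_{cv}|\ge1/2$. Choose $\sigma_v\in[0,T)$ with $\omega(\sigma_v)=\zeta_{cv}/|\zeta_{cv}|$. Normalizing two complex numbers of modulus at least $1/2$ at most doubles their distance. So \eqref{eq:zeta} implies $\|\sigma_j-\sigma_i-\ell_a\|\le4y_a$ for every arc inside a cluster. The other arcs have total weight $O(T^{-1}\log n)\cdot w^\top y$, and $\|\cdot\|\le T/2$. Hence $\sigma$ satisfies the claimed bound.

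Now let $\tau_v\coloneqq\lfloor\sigma_v+U\rfloor$ with $U$ uniform in $[0,1)$. The difference $\tau_j-\tau_i$ has mean $\sigma_j-\sigma_i$ and equals its floor or its ceiling. As $\|\cdot\|$ is concave between consecutive integers, the weighted sum does not increase in expectation. We take the best of the at most $n+1$ outcomes. Polynomially many bits of $\sigma$ suffice, because the final sum is either zero or at least the smallest positive weight.
\end{proof}

The vector $\tau$ need not be a good timetable: A transfer that is missed by one time unit contributes $w_a$ to the sum above, but $(T-1)w_a$ to the weighted slack. The rounding theorem deals with this asymmetry.

\subsection{From Timetables to Monotone Systems}

\begin{proof}[Proof of Theorem~\ref{thm:pesp}]
Let $\nu$ be an optimal $r$-local distribution for $I$ with expected slack $y$, and let $\tau$ be as in Lemma~\ref{lem:reference}. For $a=(i,j)$, let $\delta_a$ be an integer of least absolute value congruent to $\tau_j-\tau_i-\ell_a$ modulo $T$. For $x\in\Z_T^V$ put
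\[ s_a(x)\coloneqq x_j-x_i+\delta_a\in\Z . \]
The timetable $[\tau+x]_T$ has slack $[s_a(x)]_T$ on $a$. We define a system $\M$ with domains $\Z_T$ and the following constraints for each arc $a$:
\begin{enumerate}[(1)]
\item $s_a(x)\ge0$, with weight $Tw_a$,
\item $s_a(x)\le t$ for $t=0,\dots,T-2$, each with weight $w_a$,
\item if $a$ is not free, $s_a(x)\ge0$ and $s_a(x)\le u_a-\ell_a$, each with weight $TW_a$.
\end{enumerate}
All of them are difference constraints, so $\M$ is a monotone system of size $nT$.

\emph{Every assignment $x$ yields a feasible timetable of weighted slack at most $\cost(x)$.} The violated constraints (1) and (2) of an arc $a$ have weight $Tw_a$ if $s_a(x)<0$, and weight $w_a\min(s_a(x),T-1)$ otherwise. This is at least $w_a[s_a(x)]_T$. If $[\tau+x]_T$ is infeasible on a non-free arc $a$, then a constraint (3) of $a$ is violated. In that case we reset the times in the tree containing $a$ so that all arcs of the tree have slack zero. Only the free arcs incident with this tree can become more expensive, by at most $TW_a$ in total. The trees are vertex-disjoint, so each needs at most one such repair.

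\emph{We have $\lp_r(\M)\le O(\kappa\log n)\cdot\lp_r(I)$.} Draw $\pi$ locally from $\nu$, draw $U\in\Z_T$ uniformly and independently, and set $x_v\coloneqq[\pi_v-\tau_v+U]_T$. This defines an $r$-local distribution for $\M$. Fix $a=(i,j)$ and condition on $\pi_i$ and $\pi_j$. Then $x_i$ is uniform, and $x_j=[x_i+d]_T$ with $d\coloneqq y_a(\pi)-\delta_a$. So $x_j=x_i+d$ except with probability at most $|d|/T$.

If $x_j=x_i+d$, then $s_a(x)=y_a(\pi)\in[0,u_a-\ell_a]$, and the violated constraints of $a$ have weight $w_ay_a(\pi)$. Otherwise we use that all constraints of $a$ together have weight at most $4\kappa Tw_a$. Consequently,
\[ \lp_r(\M)\le\sum_{a\in A}\big(w_ay_a+4\kappa w_a(y_a+|\delta_a|)\big)\le O(\kappa\log n)\cdot w^\top y \]
by Lemma~\ref{lem:reference}. It remains to apply Theorem~\ref{thm:monotone} to $\M$.
\end{proof}

\begin{remark}
The factor $\kappa$ cannot be dropped. Let $H$ be a connected graph with $m$ edges, and let $T=3$. Take the vertices of $H$ as events. For each edge $ij$, add new events $i',j'$, an arc $(i',j')$ with bounds $[1,2]$ and weight $1$, and free arcs $(i,i')$, $(j,j')$ with lower bound $0$ and weight $\kappa/2$. This is a $\kappa$-forest instance. Its optimum is at most $m$ if $H$ is $3$-colorable, and at least $\kappa/2$ otherwise. So for every $\kappa>2m$, it is NP-hard to achieve a ratio below $\kappa/(2m)$.
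\end{remark}

\section{Applications to Cut Problems}
\label{sec:applications}

In the following problems, the graph has $n$ vertices and the deletion costs are arbitrary non-negative rationals. We assume that a feasible solution exists.

\begin{corollary}
\label{cor:applications}
Let $L\ge1$ be an integer bounded by a fixed polynomial in $n$. Consider the problem of deleting, at minimum cost,
\begin{enumerate}[\normalfont(a)]
\item edges, or non-terminal vertices, of a directed or undirected graph with non-negative integer lengths, so that no $s$--$z$ path of length at most $L$ remains;
\item arcs of a digraph with integer lengths in $[-L,L]$, so that no negative cycle remains \citep{GMM19};
\item non-terminal vertices of a graph with edge time stamps in $\{1,\dots,L\}$, so that no $s$--$z$ path with non-decreasing time stamps remains \citep{KKK02};
\item vertices of an acyclic digraph, so that no path with more than $L$ vertices remains \citep{Svensson13}.
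\end{enumerate}
Each of these problems has a deterministic $n^{o(1)}$-approximation in time $n^{O(\log^2n)}$. For fixed $\varepsilon>0$, each has an $n^\varepsilon$-approximation in time $n^{O(\log n)}$ and a $(\log n)^{O(1/\varepsilon)}$-approximation in time $2^{O(n^\varepsilon)}$. Factors polynomial in the input length are omitted.
\end{corollary}
\begin{proof}
We encode each problem as a monotone system of size $N=n^{O(1)}$ and apply Theorem~\ref{thm:monotone} with Remark~\ref{rem:choices}, rescaling $\varepsilon$. Constraints called \emph{hard} receive a weight larger than $N^{\varepsilon_B}$ times the total deletion cost. The computed assignment then satisfies them. We delete the objects whose constraints are violated.

(a) Use the domains $\{0,\dots,L+1\}$, except for $D_s=\{0\}$ and $D_z=\{L+1\}$. An arc $(i,j)$ of length $d$ gives the constraint $x_i\ge x_j-d$, weighted by its cost. Every short $s$--$z$ path contains a violated arc. Conversely, for any feasible cut, the distances from $s$ in the remaining graph, truncated at $L+1$, violate only deleted arcs. An undirected edge gives two opposite constraints, of which at most one can be violated. For vertex cuts, split each non-terminal vertex into an arc of length $0$ and make the other arcs hard.

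(b) Use the same constraints with domains $\{0,\dots,nL\}$. A set of arcs contains no negative cycle if and only if it has a feasible potential in this range.

(c) Use variables $x^{\mathrm{in}}_v,x_v^{\mathrm{out}}\in\{1,\dots,L+1\}$ with $x_s^{\mathrm{out}}=1$ and $x_z^{\mathrm{in}}=L+1$. Each direction $(i,j)$ of an edge with time stamp $t$ gives the hard constraint that $x_j^{\mathrm{in}}>t$ implies $x_i^{\mathrm{out}}>t$. Each non-terminal vertex gives the constraint $x^{\mathrm{in}}_v\ge x^{\mathrm{out}}_v$, weighted by its cost. A time-respecting path without violated vertices would force $x_z^{\mathrm{in}}\le L$. Conversely, given a separator, let $x^{\mathrm{in}}_v$ be the earliest arrival time at $v$ along paths whose inner vertices are not deleted, or $L+1$ if there is none. Put $x^{\mathrm{out}}_v=L+1$ for deleted vertices and $x^{\mathrm{out}}_v=x^{\mathrm{in}}_v$ for the other $v\ne s$.

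(d) Use variables $x_v^{\mathrm{in}},x_v^{\mathrm{out}}\in\{0,\dots,L\}$, hard constraints $x^{\mathrm{in}}_j\ge x^{\mathrm{out}}_i$ for the arcs $(i,j)$, and constraints $x^{\mathrm{out}}_v\ge x_v^{\mathrm{in}}+1$ weighted by the vertex costs. A path with more than $L$ vertices contains a violated vertex. Conversely, given a solution, let $x_v^{\mathrm{out}}$ be the number of vertices of a longest remaining path ending in $v$, and $x_v^{\mathrm{in}}=x_v^{\mathrm{out}}-1$. Deleted vertices get $x_v^{\mathrm{in}}=L$ and $x_v^{\mathrm{out}}=0$.
\end{proof}

For comparison, \citet{HKP23} give a polynomial-time $L$-approximation for (c). Corollary~\ref{cor:applications} also limits possible hardness results: Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$, none of the four problems is NP-hard to approximate within $n^\varepsilon$ for any fixed $\varepsilon>0$.

\section{Conclusion}
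\label{sec:conclusion}

Split cuts can underestimate the weighted slack of a free PESP instance by a factor proportional to the number of events. When the period time is polynomial in $n$, consistent distributions over the times of polylogarithmically many events reduce this factor to $n^{o(1)}$ on every network. The reason is a general property of monotone two-variable constraints, which also yields subpolynomial ratios for length-bounded cuts and related problems.

These are asymptotic results with large constants, and we make no claim about the PESPlib instances. They improve on the split closure when $T$ is large. For constant $T$, the bound $O(\log n)$ of Theorem~\ref{thm:split-upper} is the better one.

A constant ratio should not be expected, since free instances with $T=2$ contain the Min UnCut problem. For every constant, its Sherali--Adams ratio exceeds that constant up to some level $n^{\Omega(1)}$ \citep{CMM09}, and a recent preprint proves NP-hardness of every constant ratio \citep{OpenAI26}. It remains open whether the ratio $(nT)^\varepsilon$ can be reached in time polynomial in $nT$, and whether a polylogarithmic level already has a polylogarithmic ratio.

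\end{document}
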